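\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lct}{lct}

\begin{document}
\title[Separatrices of log canonical foliations]{Separatrices of log canonical co-rank one foliations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a log canonical co-rank one holomorphic foliation on a germ of a klt variety has a convergent separatrix, in every dimension. This answers a question of Spicer and Svaldi. We also show that a log canonical co-rank one foliation with numerically trivial canonical class on a variety of Fano type has an invariant divisor.
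\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A separatrix of a germ of a co-rank one foliation is an invariant analytic hypersurface through the base point. This paper shows that one numerical condition, log canonicity, forces a separatrix to exist, whatever the dimension.

\subsection*{Local results}

On $\C^2$ separatrices always exist \cite{CS82}. On $\C^n$ they exist for non-dicritical foliations \cite{CC92,CM92}, but Jouanolou's examples \cite{Jou79} show that a dicritical foliation may have none. Log canonical singularities are often dicritical. Spicer and Svaldi proved that they nevertheless have separatrices on isolated klt threefold singularities, and asked whether this holds on every klt germ \cite[Theorem 6.1, Question 8.1]{SS22}.

\begin{thm}[= Theorem \ref{t_main}]
Let $P\in X$ be a germ of a klt variety of any dimension, and let $\FF$ be a log canonical holomorphic foliation of co-rank one on it. Then $\FF$ has a convergent separatrix at $P$.
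\end{thm}

The foliation need not be algebraic, and no singular locus is assumed to be isolated. The ambient germ is that of an algebraic variety. This covers $\C^n$, quotient singularities and, by Artin's algebraization theorem, all isolated klt singularities. The case of $\C^n$ settles \cite[Question 8.3]{SS22} in co-rank one. The theorem fails if log canonicity is dropped, or if $X$ is only log canonical \cite[Examples 6.2, 6.3]{SS22}. In higher dimension, log canonical singularities with locally free tangent sheaf were recently characterized in \cite{BS26}; we make no assumption on the tangent sheaf.

The threefold proof rests on reduction of foliation singularities and on the foliated minimal model program. We use neither. In place of an F-dlt modification we construct a single good divisor.

\begin{thm}[= Theorem \ref{t_plt}]
Suppose in addition that $K_X$ and $K_\FF$ are Cartier. If some exceptional divisor over $X$ is an lc place of $\FF$, then so is the exceptional divisor of some plt blow up of $X$.
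\end{thm}

This divisor degenerates $\FF$ to a homogeneous foliation on a klt cone. We find a suitable invariant hypersurface on the cone and deform it back to $X$. At its general points the deformation is given by the Briot--Bouquet theorem. Log canonicity is then used in codimension two to show that it closes up to an analytic hypersurface. If there is no exceptional lc place, Malgrange's method applies instead.

\subsection*{Global results}

When the plt divisor is dicritical, the hypersurface on the cone comes from a projective statement.

\begin{thm}[= Theorem \ref{t_global} and Corollary \ref{c_global}]
Let $V$ be a projective variety of Fano type and let $(\GG,\Theta)$ be a log canonical co-rank one foliated pair, with $\Theta\ge0$ a $\Q$-divisor and $K_\GG+\Theta\equiv0$. Then $\GG$ is transversely projective and has an invariant prime divisor.
\end{thm}

This answers \cite[Question 8.2(1)]{SS22} for log canonical foliations on varieties of Fano type. Some hypothesis on the singularities is needed: the linear pull-back to $\mathbb P^{d+1}$ of Jouanolou's plane foliation of degree $d\ge2$ has trivial canonical class and no invariant divisor. For canonical singularities and $\Theta=0$ there are finer structure theorems \cite{LPT18,Dru21,DO22}. Our use of reduction modulo $p$ together with the Baum--Bott formula follows \cite{LPT18}.

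\section{Preliminaries}

\subsection*{Notations and conventions}

Our terminology is that of \cite{SS22}. In particular, $\epsilon(E)$ is $0$ if $E$ is invariant and $1$ otherwise, and $\FF$ is log canonical if $K_\FF$ is $\Q$-Cartier and $a(E,\FF)\ge-\epsilon(E)$ for all $E$. An lc place is a divisor for which equality holds.

We write $n=\dim X\ge2$ and denote the analytic local ring by $\OO$. Subvarieties, generic points and divisors over $X$ are those of $\Spec\OO$. Schemes of finite type over $\OO$ are also regarded as analytic spaces, and the results of \cite{BCHM} hold for them by \cite{LM22}. Differential forms on normal spaces are reflexive.

A klt space has a quotient singularity at a general point of a codimension two subvariety $Z$. We call the smooth quasi-\'etale cover a \emph{chart}. A \emph{slice} is a surface cut out by functions which restrict to coordinates on $Z$; its preimage in the chart is smooth. Charts exist \'etale locally at the generic point of $Z$. Weighted blow ups of $Z$ in a chart depend only on finite jets, so they define divisors over the original space.

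\subsection{Discrepancies and brackets}

Let $X$ be klt, let $\sigma$ generate its canonical sheaf, and let $\omega\ne0$ be an integrable $1$-form, possibly vanishing along divisors. For a divisor $E$ over $X$ and a form $\beta$, let $E(\beta)$ be the order of $\beta$ along $E$ \emph{as a logarithmic form}. Put
\[
A(E)=E(\sigma),\qquad B(E)=E(\sigma)-E(\omega).
\]
Thus $A$ is the log discrepancy of $X$. If $\omega$ generates $N^*_\FF$, then $B(E)=a(E,\FF)+\epsilon(E)$. We call $\omega$ \emph{log canonical} if $B\ge0$. Its zero divisor is then reduced and has no invariant component.

Consider the $\OO$-valued brackets
\[
[f_1,\dots,f_n]=\frac{df_1\wedge\dots\wedge df_n}{\sigma},\qquad
\{f_1,\dots,f_{n-1}\}=\frac{df_1\wedge\dots\wedge df_{n-1}\wedge\omega}{\sigma}.
\]
The forms $d\log f$ generate the logarithmic forms along any divisor. Hence, for a divisorial valuation $v$,
\begin{equation}\label{e_sup}
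A(v)=\sup_f\Big(\sum v(f_i)-v([f])\Big),\qquad
B(v)=\sup_f\Big(\sum v(f_i)-v(\{f\})\Big),
\end{equation}
and the suprema are attained. For other valuations we take \eqref{e_sup} as the definition.

\subsection{Plt blow ups and cones}\label{ss_cones}

A \emph{plt divisor} over a klt local scheme is the exceptional divisor $E$ of a projective birational morphism from a plt pair $(Y,E)$ with $-E$ relatively ample. It is a \emph{Koll\'ar component} if its centre is the closed point. By tie breaking and \cite{BCHM}, the log canonical threshold of a proper ideal of height at least two is computed by a plt divisor; see \cite[Proposition 2.10]{LX20}.

Let $E$ be a plt divisor with centre $W$, and let $I_k=\{f:E(f)\ge k\}$. As in \cite[\S2]{LX20}, set
\[
\XX=\Spec\bigoplus_{k\in\mathbb Z}I_k\tau^{-k},\qquad
X_0=\{\tau=0\}=\Spec\bigoplus_{k\ge0}I_k/I_{k+1}.
\]
The space $X_0$ is the relative orbifold cone over the log Fano fibration $E\to W$, and it is klt. Let $P_0\in X_0$ be the vertex over $P$. Let $\xi$ be the Euler field of the grading, so that $\xi\tau=-\tau$.

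For a form $\beta$ on $X$, the relative form $\tau^{-E(\beta)}\beta$ is regular in codimension one on $\XX$. It restricts to a non-zero form $\beta_0$ of degree $E(\beta)$ on $X_0$, the \emph{initial form} of $\beta$. The form $\sigma_0$ generates the canonical sheaf of $X_0$.

Let $\K$ be the function field of $W$, and let $z_i\in\K$ be coordinates at a general point of $W$. The generic fibre $C$ of $X_0\to W$ is the cone over a projective $\K$-variety $\Phi$ with respect to an ample $\Q$-divisor $L$. If $\Delta$ is the different, then $(\Phi,\Delta)$ is klt and $-(K_\Phi+\Delta)\sim_\Q A(E)L$. Write $\sigma_0=dz\wedge\sigma_C$, and let $\omega_C$ be the form on $C$, relative to $\K$, induced by $\omega_0$. For a form $\beta$ on $C$, let $A_C$ and $B_\beta$ be the functions \eqref{e_sup} for $(\sigma_C,\beta)$.

A homogeneous function $f$ on $C$ cuts out an effective $\Q$-divisor equivalent to $(\deg f)L$. Its order along a divisor $D$ over $\Phi$ defines a valuation $v_D$ on $C$. Let $\beta$ be an integrable $1$-form of degree $A(E)-b$ with $\beta(\xi)=0$, and let $\GG$ be the foliation it induces on a resolution $\pi\colon\Phi'\to\Phi$. Writing $\sigma_C$ and $\beta$ in terms of a rational function of degree one gives
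\begin{equation}\label{e_cone}
\begin{aligned}
K_{\Phi'}&\sim_\Q-A(E)\pi^*L+\textstyle\sum_D(A_C(v_D)-1)D,\\
K_\GG&\sim_\Q-b\,\pi^*L+\textstyle\sum_D(B_\beta(v_D)-\epsilon(D))D.
\end{aligned}
\end{equation}
Since $\beta$ is regular,
\begin{equation}\label{e_reg}
B_\beta(v_D)\le\epsilon(D)A_C(v_D)\le\epsilon(D)\quad\text{if $D$ is not $\pi$-exceptional.}
\end{equation}

\begin{lem}\label{l_lc}
If $\omega$ is log canonical and $B(E)=0$, then $\omega_0$ is log canonical.
\end{lem}

\begin{proof}
As $B(E)=0$, the $\tau$-linear extension of $\{\ \}$ is regular on $\XX$ and restricts to the bracket of $\omega_0$. Let $D$ be a divisor over $X_0$. On a birational model of $\XX$ choose coordinates $y_0,\dots,y_n$ at the generic point of $D$ such that $X_0=\{y_0=0\}$, $D=\{y_0=y_1=0\}$, $\tau=y_0y_1^a$, and $y_2,\dots,y_n$ are units. Let $v$ have weights $(N,1)$ in $(y_0,y_1)$.

Modulo $d\log\tau$, the logarithmic forms along $v$ are generated by $d\log y_1,\dots,d\log y_n$. So the supremum \eqref{e_sup} for the extended bracket is attained on $n-1$ of these coordinates, and for $N\gg0$ it equals $B_{\omega_0}(D)$. It is at least $B(v|_\OO)$, which is non-negative because $v|_\OO$ is divisorial or trivial.
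\end{proof}

\begin{lem}\label{l_transverse}
Suppose that $\omega$ has no divisorial zeros, that $E(\omega)>0$, and that the zero divisor of $\omega_0$ is reduced. Then $\omega_C\ne0$.
\end{lem}

\begin{proof}
Otherwise $\omega_0=\sum g_idz_i$, and integrability shows that the ratios of the $g_i$ lie in $\K$. Near a general point $x\in W$ we may therefore write $\omega_0=g\,dz$, with $z$ a submersion on $W$. Lift $z$ to $X$. In logarithmic coordinates along $E$ write $\omega=h(dz+\theta)$, where $\theta$ has no $dz$ term. Then $h_0=g$ and $k=E(\theta)>0$.

Let $d'$ be the differential along the fibres of $z$. Integrability gives $E(d'\theta)\ge2k$. So $d'\theta_0=0$, and $\theta_0=d'f$ with $f=\theta_0(\xi)/k$. The initial form $g\theta_0\wedge dz$ of $\omega\wedge dz$ is regular. Thus $d'f$ has at most simple poles, and $f$ has none. Adding a lift of $f$ to $z$ increases $E(\omega\wedge dz)$.

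In the limit we obtain $\hat z\in\widehat\OO_{X,x}$ with $\omega\wedge d\hat z=0$. The form $d\hat z$ has no divisorial zeros, since its initial form $dz$ has none. So $\omega$ is a unit multiple of $d\hat z$, contradicting $E(\omega)>0$.
\end{proof}

\begin{lem}\label{l_finite}
Every linear representation of the fundamental group of the smooth locus of an analytic klt germ has finite image.
\end{lem}

\begin{proof}
Fix a Koll\'ar component. Its preimage in a Galois quasi-\'etale cover is a Koll\'ar component \cite[\S2]{LX20}. The induced map of cones is crepant, hence quasi-\'etale, and has the same degree. The cone is algebraic and klt, so this degree is bounded by \cite{Bra21}. The lemma follows because finitely generated linear groups are residually finite.
\end{proof}

\subsection{Singularities in codimension two}

The following is a variant of \cite[Proposition 3.5]{LPT18} which allows divisorial zeros.

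\begin{lem}\label{l_codim2}
Let $\omega$ be log canonical, and suppose that on a chart it vanishes along the codimension two subvariety $Z$. Assume that either $\omega$ has no divisorial zeros, or $Z$ lies in an invariant hypersurface. Then, on the chart of any slice at a general point of $Z$, the vector field dual to $\omega$ has non-nilpotent linear part. In the first case, the blow up $E$ of $Z$ in the chart has $B(E)=0$.
\end{lem}

\begin{proof}
Take coordinates $x,y,z_i$ with $Z=\{x=y=0\}$, and write $\omega=g\omega'$ where $\omega'$ has no divisorial zeros. If $\omega'$ does not vanish on $Z$, then $Z$ lies in a leaf and we may take $\omega'=dy$. The weights $(1,2)$ on $(x,y)$ show that $\partial g/\partial x\ne0$ on $Z$, as required.

Suppose that $\omega'$ vanishes on $Z$. If $d\omega'$ does not, then by Kupka's theorem the foliation is pulled back from a surface, and its linear part has non-zero trace. Otherwise the linear part of $\omega'$ at each point of $Z$ is the differential of a quadratic form $q$ in $x,y$. In both cases $E(\omega')\ge2$. Hence $g$ is a unit and $B(E)=0$.

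It remains to exclude the cases $q=y^2$ and $q=0$. Here $\omega_0=dq+\sum q_idz_i$ with $q_i$ quadratic in $x,y$. By integrability, $q$ and the $q_i$ span a line at a general point of $Z$. If this line is spanned by a square, say $y^2$, then the weights $(2,3)$ give $B\le5-6<0$. If not, then $q=0$ and $\omega_0$ has reduced zero divisor, contrary to Lemma \ref{l_transverse}.
\end{proof}

\subsection{Transverse projective structures}\label{ss_proj}

Let a foliation be given by $dt+\sum a_idx_i$ in meromorphic coordinates. The Schwarzian derivative $q$, with respect to $t$, of a local first integral satisfies the compatible system
\begin{equation}\label{e_schwarz}
(\partial_{x_i}-a_i\partial_t)q-2(\partial_ta_i)q=\partial_t^3a_i .
\end{equation}
The foliation is \emph{transversely projective} if \eqref{e_schwarz} has a solution in the function field. Examples are foliations with a rational first integral, Riccati foliations, and foliations defined by a form with $d\omega=\eta\wedge\omega$ and $\eta$ closed. The property passes to pull-backs under dominant maps. It also descends from them: cut down to a finite extension and take the normalized trace of $q$.

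A solution $q$ singles out local first integrals up to M\"obius transformations. Their Schwarzian derivative with respect to a local submersion defining the foliation is meromorphic. Its poles form an invariant divisor, the \emph{polar divisor}. If this is empty, the distinguished first integrals continue over the whole regular locus, with monodromy in $\mathrm{PGL}_2(\C)$.

\subsection{Positivity}

\begin{thm}\label{t_pos}
Let $Y$ be smooth and projective, let $\GG$ be a foliation on $Y$, and let $\Gamma$ be an snc $\Q$-divisor with coefficients in $[0,1]$ and non-invariant part $\Gamma^{\rm n}$.
\begin{enumerate}
\item If $K_Y+\Gamma$ is pseudo-effective, so is $K_\GG+\Gamma^{\rm n}$.
\item If $\GG$ has no algebraically integrable subfoliation of positive rank, then $-c_1(\mathcal K)$ is pseudo-effective for every subsheaf $\mathcal K\subset\GG$.
\item If $\GG$ is induced by a fibration and $K_Y+\Gamma$ is pseudo-effective on its general fibre, then $K_\GG+\Gamma^{\rm n}$ is pseudo-effective.
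\end{enumerate}
\end{thm}

Part (1) follows from \cite[Theorem 1.3]{CP19}, and (2) from \cite[Theorem 1.1]{CP19} applied to a maximal destabilizing subsheaf. For (3) see \cite[\S3]{CP19} or \cite[Lemma 5.1]{ACSS21}.

\section{Plt blow ups extracting lc places}

In this section $P\in X$ is a germ of a klt variety, $\sigma$ generates its canonical sheaf, and $\omega$ is a log canonical generator of $N^*_\FF$.

\begin{thm}\label{t_plt}
If $B(w)=0$ for some exceptional divisor $w$ over $X$, then $B(E)=0$ for some plt divisor $E$ over $X$.
\end{thm}

Put $\fa_m=\{f:w(f)\ge m\}$ and $v(\fa_\bullet)=\inf_m v(\fa_m)/m$. The algebra $\bigoplus\fa_m$ need not be finitely generated. We therefore compare $w$ with the divisors computing the thresholds of the $\fa_m$.

\subsection{The main inequality}

\begin{prop}\label{p_ineq}
Let $\eta\in\Spec\OO$, and let $E$ be a Koll\'ar component over $\OO_\eta$ computing $\lct_\eta(\fa_m)=c/m$. If $e=E(\fa_\bullet)>0$, then
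\[
B(E)\le A(E)-ce.
\]
\end{prop}

\begin{proof}
Write $A=A(E)$, $B=B(E)$, $C=\Spec R$ and $d=\dim C$. Elements of $R$ are understood to be homogeneous. The forms $\sigma_0$ and $\omega_0$ define brackets $[\ ]_0$ and $\{\ \}_0$ on $R$. Let $\Lambda$ be the span of the initial forms of the elements of $\fa_m$ of least order. It has degree $mA/c$, and adjunction to $E$ gives
\begin{equation}\label{e_adj}
A_C(v_D)\ge\tfrac cm v_D(\Lambda)\quad\text{for every divisor $D$ over }\Phi.
\end{equation}

\textbf{Step 1.} \emph{We transfer $w$ to the cone.}

For $0\ne f\in R$, let $o(f)$ be the largest value of $w$ on an element of $\OO_\eta$ with initial form $f$. Put $\chi(f)=\lim o(f^N)/N$ and $\chi(0)=\infty$. Then
\begin{equation}\label{e_chi}
\chi(f)\le(\deg f)/e\quad(f\ne0),\qquad \chi(\Lambda)\ge m.
\end{equation}
Call a function $\chi'$ with values in $[0,\infty]$ \emph{compatible} if it vanishes on $\K^*$ and satisfies
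\begin{gather*}
\chi'(f+g)\ge\min(\chi'(f),\chi'(g))\quad\text{when }\deg f=\deg g,\\
\chi'(fg)\ge\chi'(f)+\chi'(g),\qquad\chi'(f^N)=N\chi'(f),\\
\chi'(\{f\}_0)\ge\textstyle\sum\chi'(f_i),\qquad\chi'([f]_0)\ge\sum\chi'(f_i)-A(w).
\end{gather*}
We claim that $\chi$ is compatible. Only the last line needs proof.

Let $r=n-1$, and let $\alpha,\gamma$ run over the multi-indices in $\mathbb N^r$ of size at most $k$. Put $\kappa=\sum_\alpha\alpha_1$. The determinant of the bundle of $k$-jets along the leaves is $\kappa K_\FF$, which the bracket trivializes. By normality, any functions $g_\alpha\in\OO_\eta$ therefore have a Wronskian $\mathrm{Wr}(g)\in\OO_\eta$. If $\{f\}\ne0$ and $\partial_1,\dots,\partial_r$ are the derivations tangent to $\FF$ dual to $f_1,\dots,f_r$, then
\[
\mathrm{Wr}(g)=\{f\}^\kappa\det\big(\partial^\gamma g_\alpha/\gamma!\big).
\]
When $f$ attains the supremum $B(v)$, the derivation $\partial_i$ lowers $v$ by at most $v(f_i)$. Taking $v=w$ gives $w(\mathrm{Wr}(g))\ge\sum w(g_\alpha)$.

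Now let $f_i\in R$ with $\{f\}_0\ne0$, so that lifts of the $f_i$ attain $B(E)$. If $g_\alpha$ has initial form $f^\alpha$, the formula shows that $\mathrm{Wr}(g)$ has initial form $\{f\}_0^\kappa$. Hence
\[
o(\{f\}_0^\kappa)\ge\sum_\alpha\sum_io(f_i^{\alpha_i}).
\]
Divide by $\kappa$ and let $k\to\infty$ to get the first inequality. The same argument with $T_X$ in place of $\FF$ gives the second.

\textbf{Step 2.} \emph{There is a constant $k_1$ such that, for each $0\ne h\in R$, some compatible valuation $v\ge\chi$ has $v(h)\le(\deg h+k_1)/e$.}

We adapt the proof of \cite[Theorem 1.2.1]{Ber90}. For $\chi'$ compatible and $\chi'(g)<\infty$, define the increasing limit
\[
\chi'_g(f)=\lim_N\big(\chi'(g^Nf)-N\chi'(g)\big).
\]
Then $\chi'_g\ge\chi'$, and $\chi'_g(gf)=\chi'(g)+\chi'_g(f)$ for all $f$. An element which is multiplicative for $\chi'$ remains so for $\chi'_g$, with the same value.

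The function $\chi'_g$ is compatible. Indeed, either bracket satisfies an identity
\[
\{g^Nf_1,\dots,g^Nf_r\}_0=g^{rN-1}\big(g\{f\}_0+NU\big)
\]
with $U$ independent of $N$. Apply the inequality for $\chi'$ with $N$ and $N+1$, eliminate $U$, and let $N\to\infty$.

Fix $g_0\ne0$ with $R[1/g_0]$ smooth, and put $k_1=\deg g_0$. Start from $\chi_{g_0h}$ and apply Zorn's lemma to the compatible functions for which $g_0h$ is multiplicative with value $\chi(g_0h)$. A maximal one, $v$, is multiplicative. The elements with $v=\infty$ span a prime ideal which avoids $g_0$ and is stable under all the derivations $[f_1,\dots,f_{n-1},\cdot\,]_0$. These generate all derivations where $g_0\ne0$, so the ideal is zero. The bound on $v(h)$ follows from \eqref{e_chi}.

\textbf{Step 3.} \emph{We construct suitable functions $h$.}

Choose a non-zero form $\beta$ on $C$, homogeneous of degree $A-B$, as follows. If $\omega_C=0$, take a non-zero coefficient of $\omega_0=\sum g_idz_i$. If $\omega_C(\xi)\ne0$, take this function. Otherwise take $\omega_C$. In the first and third cases, $df\wedge\beta/\sigma_C$ is, up to sign, a bracket $\{\ \}_0$ of the $f_i$ and some of the $z_j$. In the second it is $\sum\pm(\deg f_i)f_i\{z,f_1,\dots,\widehat{f_i},\dots,f_d\}_0$. So, computing with homogeneous arguments, every compatible valuation satisfies
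\begin{equation}\label{e_comp}
B_\beta(v)\le0,\qquad A_C(v)\le A(w).
\end{equation}

Put $\varphi(v)=\frac cmv(\Lambda)-B_\beta(v)$ and fix $k\ge1$. We claim that for every finite set of divisors $D$ over $\Phi$ there is an effective $\Xi\sim_\Q(A-B+\frac1k)L$ whose order along each of them is at least $\varphi(v_D)$. If $\beta$ is a function, this follows from \eqref{e_adj}, since $v_D(\beta)=A_C(v_D)-B_\beta(v_D)$.

Otherwise let $\pi\colon\Phi'\to\Phi$ be a log resolution of $\Delta$, $\Lambda$ and the given divisors. Let $M$ be $c/m$ times the moving part of $\Lambda$, represented by a general divisor with small coefficients. Let $\Gamma=\sum\gamma_DD$, where
\[
\gamma_D=\max\big(0,\,1-A_C(v_D)+\tfrac cmv_D(\Lambda)\big)\le1.
\]
By \eqref{e_cone}, $K_{\Phi'}+\Gamma+M$ is pseudo-effective. By Theorem \ref{t_pos}(1), so is
\[
K_\GG+\Gamma^{\rm n}+M\sim_\Q(A-B)\pi^*L-\sum_D\big(\varphi(v_D)+\epsilon(D)(1-\gamma_D)\big)D.
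\]
By \eqref{e_reg}, the non-exceptional coefficients in the last sum are non-negative. Adding the big divisor $\frac1k\pi^*L$ and pushing forward proves the claim.

Let $r_0L$ be a very ample Cartier divisor, and let $l$ be the least multiple of $r_0$ with $l\ge k(A-B)+1+dr_0$. By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal J(\Phi,\Delta+k\Xi)\otimes\OO_\Phi(lL)$ is globally generated. Thus any finitely many of the linear conditions $v_D(h)\ge k\varphi(v_D)-A_C(v_D)$ have a non-zero solution $h\in R_l$. As $R_l$ has finite dimension, one $h\ne0$ satisfies them all. Since $l\ge k(A-B)$, we get
\begin{equation}\label{e_h}
v'(h)\ge k\varphi(v')-A_C(v')\quad\text{for all }v'=\lambda v_D+t\deg,\quad\lambda,t\ge0.
\end{equation}
Moreover $\deg h\le k(A-B)+k_2$, with $k_2$ independent of $k$.

\textbf{Step 4.} \emph{Conclusion.}

Take $v$ as in Step 2 for this $h$, and let $\delta>0$. Choose $f_1,\dots,f_d$ with $v(\sigma_C/\bigwedge d\log f_i)\ge A_C(v)-\delta$, and write $\beta=\sum g_I\,d\log f_I$. Since $B_\beta(v)\le0$, we have $v(g_I)\ge A_C(v)-\delta$.

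List $h$, the $g_I$, a basis of $\Lambda$, generators of $R$, and a rational function $\ell$ of degree one. Take a log resolution of $\Delta$ and of the divisors of these elements. Let $y_i$ be equations of the components through the centre of $v$. The monomial valuation agreeing with $v$ on $\ell$ and the $y_i$ agrees with $v$ on the list. By \eqref{e_sup}, its log discrepancy is at most $A_C(v)$.

Perturb its weights to rational ones. This gives $v'$ as in \eqref{e_h}, within $\delta$ of $v$ on the list and with $A_C(v')\le A_C(v)+\delta$. Then
\[
B_\beta(v')\le A_C(v')-\min_I v'(g_I)\le3\delta.
\]
Letting $\delta\to0$ in \eqref{e_h}, and using \eqref{e_chi} and \eqref{e_comp}, we find
\[
\frac{k(A-B)+k_1+k_2}{e}\ge v(h)\ge kc-A(w).
\]
Now let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t_plt}}

We use Xu's compactness theorem \cite[\S3]{Xu20}: over an algebraic klt singularity, a sequence of Koll\'ar components with bounded normalized volume, rescaled to have log discrepancy one, has a subsequence converging to a quasi-monomial valuation. The choice of the sequence below follows \cite{LX20,Xu20}.

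\begin{proof}[Proof of Theorem \ref{t_plt}]
Let $c=\lct(\fa_\bullet)\le A(w)$, and let $\eta$ be a minimal prime of the asymptotic multiplier ideal $\mathcal J(c\cdot\fa_\bullet)$. For $m$ sufficiently divisible, $(X,\fa_m^{c/m})$ is klt on the punctured spectrum of $\OO_\eta$ but not at $\eta$. Hence $\lct_\eta(\fa_m)=c_m/m$, with $c_m\le c$ and $c_m\to c$, is computed by a Koll\'ar component $E_m$ over $\OO_\eta$. Rescale it to a valuation $u_m$ with $u_m(\fa_m)=m$ and $A(u_m)=c_m$.

There are $c'>c$ and $N$ such that $\mathfrak m_\eta^N\subset\mathcal J(\fa_m^{c'/m})_\eta$ for all sufficiently divisible $m$. Therefore $u_m(\mathfrak m_\eta)\ge(c'-c)/N$, and the normalized volumes of the $u_m$ are bounded.

We next show that $u_m(\fa_\bullet)\to1$, by the method of \cite{ELS03}. Let $Y\to X$ be a projective resolution on which $w$ appears, and let $J_m$ be the asymptotic multiplier ideal of $m\cdot\fa_\bullet\OO_Y$ on $Y$. Then $w(J_m)\ge m$. There is a fixed effective divisor $D$ such that every $J_m(D)$ is globally generated. Choosing $0\ne g\in\OO$ with $\operatorname{div}_Yg\ge D$, we get $gJ_m\subset\fa_m\OO_Y$. Subadditivity gives $\fa_{mk}\OO_Y\subset J_m^k$. Hence
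\[
1\ge u_m(\fa_\bullet)\ge1-\frac{u_m(g)}m\ge1-\frac{c}{m\lct(g)}.
\]
Proposition \ref{p_ineq} now shows that $B(u_m)\to0$.

Let $\K$ be the residue field at $\eta$, and choose an algebraic map $X\to\mathbb A^{\dim\bar\eta}$ which is finite on the germ $\bar\eta$. Its generic fibre, after base change to $\K$, is klt and has a $\K$-point with completed local ring $\widehat\OO_\eta$. The $E_m$ define Koll\'ar components over this point, and remain such over $\overline\K$. By Xu's theorem we may assume that $u_m\to u$, where $u$ is an Abhyankar valuation of $\OO_\eta$. It is therefore quasi-monomial \cite[\S3]{JM12}. By \eqref{e_sup} and the estimates above,
\[
B(u)\le0,\qquad A(u)\le c,\qquad u(\fa_\bullet)\ge1.
\]

Write $u=v_\alpha$ as a monomial valuation with $\Q$-linearly independent weights. In logarithmic coordinates write $\omega=\sum g_i\,d\log y_i$. The function
\[
b(\gamma)=A(v_\gamma)-\min_iv_\gamma(g_i)
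\]
is piecewise linear with integer coefficients, hence linear near $\alpha$. For rational $\gamma$ it equals $B(v_\gamma)\ge0$, while $b(\alpha)\le B(u)\le0$. So $b$ vanishes near $\alpha$.

The function $A(v_\gamma)-c\,v_\gamma(\fa_\bullet)$ is convex and homogeneous, hence locally Lipschitz, and it is non-positive at $\alpha$. Integer vectors come arbitrarily close to the ray through $\alpha$. We obtain an exceptional divisor $w'$ with
\[
B(w')=0,\qquad A(w')-c\,w'(\fa_\bullet)<1.
\]
For $c''<c$ close to $c$ and $m$ sufficiently divisible, the pair $(X,\fa_m^{c''/m})$ is klt at $P$ and $w'$ has log discrepancy less than one. By \cite[Corollary 1.4.3]{BCHM}, $w'$ can be extracted on a model of Fano type over $X$. So its valuation ideals $\fa'_m$ form a finitely generated algebra.

Choose $m$ with $\fa'_{mk}=(\fa'_m)^k$ for all $k$, and let $E$ be a plt divisor computing $\lct(\fa'_m)$. Apply Proposition \ref{p_ineq} to $w'$ at the generic point of the centre of $E$. It gives $B(E)\le0$, so $B(E)=0$.
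\end{proof}

\section{Foliations with trivial canonical class}

Any co-rank one foliation $\GG$ on a projective variety $V$ is the pull-back, under a rational map $\psi\colon V\dashrightarrow T$ with irreducible general fibre, of a foliation $\GG_T$ with no algebraically integrable subfoliation of positive rank \cite[\S2]{LPT18}. We call a divisor over $V$ \emph{horizontal} if it dominates $T$, and \emph{vertical} otherwise. Horizontal divisors are not invariant.

\begin{thm}\label{t_global}
Let $V$ be of Fano type over an algebraically closed field of characteristic zero. Let $\Theta\ge0$ satisfy $K_\GG+\Theta\sim_\Q0$, and assume that $a(D,\GG,\Theta)\ge-1$ for every horizontal $D$. Then:
\begin{enumerate}
\item $a(D,\GG,\Theta)\ge0$ for every vertical $D$, so $(\GG,\Theta)$ is log canonical;
\item $\GG$ and $\GG_T$ are transversely projective.
\end{enumerate}
\end{thm}

\begin{proof}
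We may work over $\C$. Degrees are taken with respect to a fixed polarization of $V$.

\textbf{Step 1.} \emph{Proof of (1).}

Let $\HH$ be the foliation induced by $\psi$. Call a saturated subsheaf $\HH\subset\mathcal K\subset\GG$ \emph{basic} if $[\HH,\mathcal K]\subset\mathcal K$. Such a sheaf is the preimage of a subsheaf $\mathcal K_T\subset\GG_T$.

Let $V'\to V$ be a resolution on which $\psi$ is a morphism and the crepant pull-back $\Theta'$ of $\Theta$ is snc. Choose a smooth model of $T$ on which every vertical divisor of $V'$ dominates a divisor. In codimension one on $V'$ there is then a generic isomorphism $\mathcal K/\HH\to\psi^*\mathcal K_T$. By Theorem \ref{t_pos}(2), $-c_1(\mathcal K/\HH)$ is pseudo-effective.

Let $\Gamma$ be the positive part of the horizontal part of $\Theta'$. Its coefficients are at most one. On a general fibre of $\psi$, the divisor $K_{V'}+\Gamma$ is equivalent to the restriction of $\Gamma-\Theta'$, which is effective. By Theorem \ref{t_pos}(3),
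\[
\Gamma-\Theta'\sim_\Q(K_\HH+\Gamma)-c_1(\GG/\HH)
\]
is a sum of two pseudo-effective classes. Its push-forward to $V$ is anti-effective, hence zero. A pseudo-effective exceptional divisor is effective, which proves (1). We also get $\deg(\GG/\HH)=0$, and so
\begin{equation}\label{e_slope}
\deg(\GG/\mathcal K)\ge0\quad\text{for every basic }\mathcal K.
\end{equation}

For (2) we may assume that $\dim T\ge2$. Spread out over a finitely generated $\mathbb Z$-algebra. Torsion-free quotients of $\GG$ of negative degree form a bounded family, by Grothendieck's lemma, and being basic is a constructible condition. After localizing, \eqref{e_slope} therefore holds on all closed fibres.

\textbf{Step 2.} \emph{Suppose that a Zariski dense set of reductions of $\GG$ is not $p$-closed.}

Fix a rational form $\omega$ defining $\GG$, and work on such a reduction. Choose a rational vector field $\partial$ tangent to $\GG$ with $f=\omega(\partial^p)\ne0$. Then $\omega/f$ is closed \cite[Theorem 6.2]{CLLPT}. The ratio of two such functions $f$ is a first integral, hence a $p$-th power. It follows that the kernel $\mathcal K$ of $\partial\mapsto\omega(\partial^p)$ has co-rank one in $\GG$, and that
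\[
N_\GG\sim p\,c_1(\GG/\mathcal K)+\Delta_p,\qquad
\operatorname{div}f\equiv\operatorname{div}\omega+\Delta_p\pmod p
\]
for an effective divisor $\Delta_p$. The sheaf $\mathcal K$ comes from $T$, so it is basic. By \eqref{e_slope}, $\deg\Delta_p\le\deg N_\GG$.

Thus the polar divisor of $\eta=df/f$ has degree bounded independently of the reduction. The equations $d\eta=0$ and $d\omega=\eta\wedge\omega$ have solutions of bounded degree on a dense set of fibres. By Chevalley's theorem they have a solution in characteristic zero, which proves (2).

\textbf{Step 3.} \emph{Suppose that, after localizing, all reductions are $p$-closed.}

Take a small $\Q$-factorialization of $V$ and run an $N_\GG$-MMP, which is possible because $V$ is of Fano type \cite{BCHM}. This does not change the discrepancies of $(\GG,\Theta)$. We reach either a Mori fibre space or a model on which $N_\GG$ is semi-ample.

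Let $F$ be a general fibre of the resulting fibration. It is of Fano type, and $N^*_\GG|_F$ is ample or torsion. The map $N^*_\GG|_F\to\Omega^{[1]}_F$ vanishes. In the ample case this follows from Bogomolov--Sommese vanishing, or from degrees if $F=\mathbb P^1$. In the torsion case it holds because quasi-\'etale covers of $F$ carry no reflexive $1$-forms. See \cite{GKKP} for both facts. Thus $F$ is tangent to $\GG$, and $N^*_\GG|_F$ embeds in the trivial conormal bundle of $F$. This rules out the Mori fibre space. As $\dim T\ge2$, it also shows that $N_\GG$ has Iitaka dimension at least two.

Let $\Sigma$ be a general complete intersection surface of high degree, so that $N_{\GG|_\Sigma}=N_\GG|_\Sigma$ has positive square. Resolve $\Sigma$ and reduce the singularities of $\GG|_\Sigma$, and let $N'$ be the resulting normal bundle. By $p$-closedness, every singularity has linear part $y\,dx+\rho x\,dy$ with $\rho\in\Q_{>0}$ \cite[\S II.1]{McQ08}. Let $D$ be a $\Q$-divisor supported on invariant curves, with local coefficients $a$ on $\{x=0\}$ and $b$ on $\{y=0\}$. The Baum--Bott, Camacho--Sad and variation formulas \cite{Bru15} give
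\[
(N'-D)^2=-\sum\frac{\big(\rho(1-a)-(1-b)\big)^2}{\rho}\le0,
\]
the sum being over the singular points. So some exceptional curve over $\Sigma$ is not invariant.

It cannot lie over a point where $\GG$ is regular on a chart, since there $\GG$ has a holomorphic first integral. So it lies over a general point of a codimension two singular component $Z$ in a chart. By Lemma \ref{l_codim2} and the Poincar\'e--Dulac theorem, the transverse type along $Z$ is a linear vector field with positive integer eigenvalues. By Kupka's theorem $\GG$ is locally a product along $Z$.

The corresponding weighted blow up extracts a non-invariant divisor $E_Z$ of discrepancy at most $-1$. The foliation induced on $E_Z$ is a Riccati foliation over $Z$. By (1), $E_Z$ dominates $T$. Hence $\GG_T$ has a transversely projective pull-back, and (2) follows.
\end{proof}

\begin{cor}\label{c_global}
Under the hypotheses of Theorem \ref{t_global}, $\GG$ has an invariant prime divisor.
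\end{cor}

\begin{proof}
The polar divisor is invariant. If it is empty, the monodromy is finite, because $\pi_1(V_{\rm reg})$ is finite \cite{Bra21}. Then $\GG$ has a rational first integral.
\end{proof}

\section{Invariant hypersurfaces on the cone}

In this section and the next, $\omega$ is a log canonical generator of $N^*_\FF$ and $E$ is a plt divisor with $B(E)=0$. Then $\omega_0$ has degree $A=A(E)>0$, and it is log canonical by Lemma \ref{l_lc}. Let $\FF_0$ be the foliation it defines.

Let $S_0\subset X_0$ be a hypersurface germ through $P_0$, invariant under $\FF_0$ and $\xi$. At a general point of a component choose a submersive first integral $y$ vanishing on $S_0$. Then $\xi y=\nu y+O(y^2)$, and we call the constant $\nu$ the \emph{exponent} of the component.

A \emph{saddle} is a slice, through a point of $S_0$, on whose chart $\omega_0$ has linear part proportional to $py\,dx+qx\,dy$ with $p,q\in\mathbb Z_{>0}$. It is \emph{Morse} if it has the first integral $xy$ in suitable coordinates.

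\begin{definition}\label{d_adm}
We call $S_0$ \emph{admissible} if:
\begin{enumerate}
\item no exponent lies in $\Q_{<0}$;
\item $S_0$ contains both separatrices of every Morse saddle;
\item when $\omega_0(\xi)\ne0$, it contains both separatrices of every saddle.
\end{enumerate}
\end{definition}

\begin{prop}\label{p_adm}
There is an admissible hypersurface.
\end{prop}

\begin{proof}
\textbf{Case 1.} \emph{The function $h=\omega_0(\xi)$ is not zero.}

As $\xi$ is a transverse symmetry, $\alpha=\omega_0/h$ is closed. Its polar components are invariant, and near them $\alpha=dy/\xi y$. So a simple pole has residue $1/\nu$, and a multiple pole has $\nu=0$. Let $S_0$ be the union of the polar components with $\nu\notin\Q_{<0}$.

Suppose that $S_0$ is empty. Then the closed form $\alpha-\frac1Ad\log h$ has a simple pole with negative residue along every component of $\{h=0\}$, and no other poles. It is killed by $\xi$, so it descends to $\Phi$. It has at least one pole there, as $A>0$. This contradicts the residue theorem on a general complete intersection curve. Hence $S_0$ is non-empty.

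On the chart of a saddle, take the separatrices as coordinate axes. Then $\alpha$ is a unit multiple of $x^{-k}y^{-l}\omega_0$. Its lowest order part is closed, so $(k-1,l-1)$ is proportional to $(p,q)$. One axis lies in $S_0$. Therefore either both poles are multiple, or both are simple with residues in the ratio $p:q$. In both cases the other axis lies in $S_0$.

\textbf{Case 2.} \emph{We have $\omega_0(\xi)=0$.}

All exponents now vanish. We first show that $\FF_0$ is transversely projective, and for this we may extend $\K$ algebraically.

By Lemma \ref{l_transverse}, $\beta=\omega_C$ is not zero. It defines a foliation $\GG$ on the Fano type variety $\Phi$. By \eqref{e_cone} and \eqref{e_reg}, there is $\Theta\ge0$ with $K_\GG+\Theta\sim_\Q0$ and
\[
a(D,\GG,\Theta)=B_\beta(v_D)-\epsilon(D).
\]
Let $\psi\colon\Phi\dashrightarrow T$ be as in the previous section. In coordinates $t,x_i$ on $T$,
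\[
\omega_0=g\Big(dt+\sum a_i\,dx_i+\sum b_j\,dz_j\Big),\qquad a_i\in\K(T).
\]
Integrability shows that the $b_j$ are constant along the fibres of $C\dashrightarrow T$, so $b_j\in\K(T)$. For horizontal $D$, both $\omega_0$ and $\beta$ thus have order $v_D(g)$. Hence $B_\beta(v_D)=B_{\omega_0}(v_D)\ge0$, and Theorem \ref{t_global} applies.

Suppose that $T=\mathbb P^1$, and fix a finite point $t_0$. Let $D\subset\Phi$ be a prime divisor in the member $t=t_0$ of the pencil. Let $l$ be the order of $t-t_0$ along the cone over $D$. By Theorem \ref{t_global}(1), $\beta$ does not vanish along this cone, so $g$ has order $1-l$ there. Since
\[
\omega_0=g\,d(t-t_0)+g\sum(b_j+\partial_{z_j}t_0)\,dz_j
\]
is regular, no $b_j$ has a pole at $t_0$. The same argument in the coordinate $1/t$ shows that the $b_j$ are polynomials of degree at most two. So $\FF_0$ is the pull-back of a Riccati foliation.

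Suppose that $\dim T\ge2$, so that the rational first integrals of $\GG_T$ lie in $\K$. Theorem \ref{t_global}(2) gives a solution of those equations \eqref{e_schwarz} which correspond to the $x_i$. By compatibility, its defects in the equations for the $z_j$ solve the homogeneous equations for the $x_i$. If the defects vanish we are done.

Otherwise let $u$ be a non-zero defect. It spans the solutions of those homogeneous equations over $\K$. So the operator on the left of \eqref{e_schwarz} for $z_j$ sends $u$ to $k_ju$ with $k_j\in\K$, and $\sum k_jdz_j$ is closed. There is then a local first integral $f$ with
\[
(\partial_tf)^2=u\exp\Big(-\int\sum k_j\,dz_j\Big).
\]
Its Schwarzian derivative depends only on $\partial_tu/u$, hence is rational. Thus $\FF_0$ is transversely projective in all cases.

If the polar divisor on $X_0$ is non-empty, let $S_0$ be its support. It is $\xi$-invariant, so it contains $P_0$. At a Morse saddle the Schwarzian derivative with respect to $xy$ is a meromorphic function of $xy$. It has a pole along one axis exactly when it has one along the other, so $S_0$ is admissible.

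If the polar divisor is empty, Lemma \ref{l_finite} shows that the monodromy is finite. Then $\FF_0$ has a non-constant meromorphic first integral near $P_0$. Let $S_0$ be a full fibre through $P_0$. It is admissible for the same reason.
\end{proof}

\section{Lifting invariant hypersurfaces}

\begin{thm}\label{t_lift}
If $X_0$ contains an admissible hypersurface $S_0$, then $\FF$ has a separatrix at $P$.
\end{thm}

\subsection{Regular points}

Let $S_0^\circ\subset S_0$ be the dense open set where $X_0$ is smooth and $\omega_0\ne0$. Near a point of $S_0^\circ$ choose a submersive first integral $y$ of the relative form $\tau^{-A}\omega$, with $S_0=\{y=\tau=0\}$. Then $\xi y=g(y,\tau)$, where $g(y,0)=\nu y+O(y^2)$. The pull-back of $\omega$ to $\XX$ kills $\xi$, so it is a unit multiple of
\begin{equation}\label{e_bb}
\tau^{A-1}\big(\tau\,dy+g(y,\tau)\,d\tau\big).
\end{equation}
As $\nu\notin\Q_{<0}$, the Briot--Bouquet theorem shows that $\tau\,dy+g\,d\tau=0$ has exactly one integral curve through the origin other than $\tau=0$. It is a convergent graph $y=y(\tau)$. By uniqueness these graphs glue to a smooth hypersurface germ $S^\circ\subset\XX$ along $S_0^\circ$. It is transverse to $X_0$ and tangent to $\xi$, and $\omega$ vanishes on it.

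Choose functions $x=(x_1,\dots,x_{n-1})$ on $\XX$ giving a finite map $S_0\to U$, where $U$ is a neighbourhood of $0\in\C^{n-1}$. Let $D\subset U$ be a hypersurface outside which this map is \'etale and $S_0=S_0^\circ$. Over $U\setminus D$ we use $(x,\tau)$ as coordinates on $S^\circ$.

For $f$ holomorphic near $P_0$, \emph{the Taylor coefficients in $\tau$ of $f|_{S^\circ}$ are meromorphic on $S_0$}. To see this, replace $y$ by a function on $\XX$ which generically cuts out $S_0$ in $X_0$. For fixed $x$, the equation keeps the shape \eqref{e_bb}, now with $g$ meromorphic on $\XX$. The coefficients of its solution $\sum y_k\tau^k$ are found recursively: $(k+\nu)y_k$ is a polynomial in the earlier ones, with coefficients meromorphic on $S_0$.

\subsection{Points of codimension two}

Near a general point of $D$ change coordinates to $(x_1,z)$, with $D=\{x_1=0\}$. Let $Q\in S_0$ lie over this point, and let $\Sigma=\{z=\tau=0\}$ be the slice through $Q$. For each branch $b$ of $S_0\cap\Sigma$ and small $(z,\tau)$, let $\gamma_b(z,\tau)\subset S^\circ$ be the loop near $b$ lying over a small circle $|x_1|=\text{const}$. The next lemma is a moment condition, of the kind used by Harvey and Lawson \cite{HL75} to recognize boundaries of analytic curves.

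\begin{lem}\label{l_moment}
For every function $f$ holomorphic near $Q$,
\[
\sum_b\int_{\gamma_b(z,\tau)}f\,dx_1=0.
\]
\end{lem}

\begin{proof}
If $Q\in S_0^\circ$ this is Cauchy's theorem, so assume that $Q\notin S_0^\circ$. The vector field $\partial=\{z,\cdot\,\}$ is regular on $\XX$, kills $z$ and $\tau$, and is tangent to $S^\circ$. It vanishes at $Q$, because either $\omega_0(Q)=0$ or $Q$ is an isolated singularity of $\Sigma$. On the chart, $\omega_0$ thus vanishes on the tangent space of the slice. It also vanishes along the codimension two subvariety through $Q$, which lies in $S_0$. By Lemma \ref{l_codim2}, the eigenvalues $\lambda_1,\lambda_2$ of $\partial$ on the chart of $\Sigma$ are not both zero.

It suffices to prove the identity on each line in the $(z,\tau)$-space which passes through the origin and is not contained in $\tau=0$. Let $s$ be a parameter on such a line, and let $\widehat{\mathcal A}$ be the completed local ring at $Q$ of its preimage in $\XX$. Choose generators $s,u_1,\dots,u_N$ of the maximal ideal such that the $u_j$ induce a minimal system on $\Sigma$ and are eigenvectors for the semisimple part of $\partial$. Their eigenvalues $\mu_j$ lie in $\mathbb N\lambda_1+\mathbb N\lambda_2$.

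Fix a branch $b$, with a uniformizer $t$ which is a root of $x_1$. By the meromorphy established above, restriction to $S^\circ$ gives a homomorphism
\[
\phi\colon\widehat{\mathcal A}\to\C((t))[[s]].
\]
It is continuous modulo each power of $s$. It carries $\partial$ to a derivation $a(t,s)\partial_t$, where $0\ne a(t,0)=\mu t+O(t^2)$. The Taylor series of $\int_{\gamma_b}f\,dx_1$ is $2\pi i$ times the residue of $\phi(f)\,d\phi(x_1)$.

We say that $b$ is of \emph{disc type} if $\phi(\widehat{\mathcal A})\subset\C[[t',s]]$ for some $t'$ which is a uniformizer modulo $s$. The residue then vanishes.

\textbf{Case 1.} \emph{$\mu=0$.}

Then one of the $\lambda_i$ is zero, and $b$ is the fixed curve of the semisimple part of $\partial$ on $\Sigma$. The group of the chart is diagonal in formal eigencoordinates. So exactly one generator, say $u_1$, has eigenvalue zero, and it restricts to a uniformizer on $b$.

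The column $u$ of the remaining generators satisfies $\partial u=Mu$ for an invertible matrix $M$ over $\widehat{\mathcal A}$. If $\phi(u)\ne0$, its lowest coefficient in $s$ is a vector $y(t)\ne0$ of Laurent series with $a(t,0)y'=M(t)y$. This is impossible, as the left side has higher order in $t$ than the right. So $\phi(u)=0$, and $b$ is of disc type with $t'=\phi(u_1)$.

\textbf{Case 2.} \emph{$\mu\ne0$.}

Let $2\pi i/\mu(s)$ be the period of $dt/a$, and put $t'=\exp(\mu(s)\int dt/a)$. This is a holomorphic coordinate near $\gamma_b$, a uniformizer modulo $s$, and $a\partial_t=\mu(s)t'\partial_{t'}$. Since $(\partial-\mu_j)^ku_j\to0$ as $k\to\infty$, we have
\[
\phi(u_j)=c_j(s)\,t'^{\,k_j},\qquad k_j=\mu_j/\mu,
\]
with $c_j=0$ unless $k_j\in\mathbb Z$. If no negative exponent occurs, $b$ is of disc type.

If every branch is of disc type the lemma is proved. Suppose, then, that a negative exponent occurs for $b$. Then $\lambda_1/\lambda_2\in\Q_{<0}$, so $\Sigma$ is a saddle. Let $b'$ be its other separatrix. After replacing $s$ by a root,
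\[
m=\min_{k_j<0}\frac{\operatorname{ord}c_j}{|k_j|}
\]
is a positive integer. Put $t''=s^m/t'$.

For holomorphic $f$, the coefficient of $t'^{-k}$ in $\phi(f)$ vanishes to order at least $km$ in $s$. By the Cauchy estimates and the Schwarz lemma, $\phi(f)$ is a convergent series in $t',t'',s$. So $\phi$ defines a holomorphic germ
\[
\Psi\colon\mathcal N=\{t't''=s^m\}\longrightarrow\XX.
\]
It satisfies $\Psi^*\omega=0$ and carries $\mu(s)(t'\partial_{t'}-t''\partial_{t''})$ to $\partial$. By the choice of $m$ it is non-constant on the $t''$-axis, which it therefore maps onto $b'$.

We claim that $b'\subset S_0$. By admissibility, it is enough to show that the saddle is Morse when $\omega_0(\xi)=0$. In that case \eqref{e_bb} shows that $\hat\omega=\tau^{-A}\omega$ is a regular absolute form on $\XX$. The field $\partial$ has no zeros on $\Psi(\mathcal N\setminus0)$. The fibres of $(z,\tau)$ are normal surfaces, so along this set $\XX$ is smooth and $\hat\omega\ne0$. Thus $\Psi$ maps $\mathcal N\setminus0$ into a leaf of a regular foliation.

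The fundamental group of $\mathcal N\setminus0$ is finite. Hence the holonomy of $b$ is periodic. For the same reason, the closed leafwise form $\eta$ defined by $d\hat\omega=\eta\wedge\hat\omega$ has zero period on $\gamma_b$. That period is a non-zero multiple of $\lambda_1+\lambda_2$, so $\lambda_1=-\lambda_2$. A saddle with periodic holonomy is orbitally linearizable \cite{MM80}. Our saddle is therefore Morse, proving the claim.

By the uniqueness of integral curves in \eqref{e_bb}, $\Psi$ maps a neighbourhood of a circle in the $t''$-axis into $S^\circ$. There it commutes with the flows, so it is a cyclic cover of the annulus around $\gamma_{b'}$. If the degree exceeded one, $\Psi$ would be invariant under a non-trivial rotation $(t',t'')\mapsto(\zeta t',\zeta^{-1}t'')$. This is impossible, since it is injective near $\gamma_b$.

For $s\ne0$, the loops $\gamma_b$ and $\gamma_{b'}$ therefore together bound the image of an annulus in $\mathcal N$. They account for all the branches, and the lemma follows from Cauchy's theorem.
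\end{proof}

\subsection{Proof of Theorem \ref{t_lift}}

\begin{proof}[Proof of Theorem \ref{t_lift}]
For $f$ holomorphic near $P_0$, let $\sum T_k(x)\tau^k$ be the trace of $f|_{S^\circ}$ under $(x,\tau)$. It is holomorphic near $(U\setminus D)\times0$. Apply Lemma \ref{l_moment} to the functions $fx_1^j$, $j\ge0$. It shows that each $T_k$ extends across the general points of $D$, and hence to $U$. By the maximum principle, $|T_k|$ is bounded near $0$ by its supremum on a fixed compact subset of $U\setminus D$. So the trace converges near the origin.

Choose $f$ with $(x,f)$ finite on $X_0$ at $P_0$. By Newton's identities, the characteristic polynomial of $f|_{S^\circ}$ has coefficients in $\C\{x,\tau\}$. Evaluating it at $f$ gives a non-zero holomorphic function near $P_0$ which vanishes on $S^\circ$. As $S^\circ$ is tangent to $\xi$, every homogeneous component of this function vanishes on $S^\circ$.

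A homogeneous convergent series in the generators of $\bigoplus I_k\tau^{-k}$ has the form $\tau^{-k}h$ with $h\in\OO$, as one sees by fixing a small $\tau\ne0$. We thus obtain $0\ne h\in\OO$ vanishing on the image of $S^\circ\setminus X_0$ in $X$. This image contains open pieces of leaves of $\FF$ arbitrarily close to $P$. So some component of $\{h=0\}$ through $P$ is invariant.
\end{proof}

\section{Existence of separatrices}

\begin{thm}\label{t_main}
A log canonical co-rank one holomorphic foliation on a germ $P\in X$ of a klt variety has a convergent separatrix at $P$.
\end{thm}

It remains to treat foliations without exceptional lc places. We use Godbillon--Vey sequences, as Malgrange \cite{Mal76} did on smooth germs and as was done on singular germs in \cite{CLN08}, \cite[\S5]{SS22} and \cite{CS26}.

\begin{prop}\label{p_malgrange}
Let $P\in X$ be klt and let $\omega$ generate $N^*_\FF$. Suppose that, outside a closed subset $Z$ of codimension at least three, $X$ is covered by charts on which $\omega$ has no zeros. Then $\FF$ has a separatrix at $P$.
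\end{prop}

\begin{proof}
Take a small Stein representative. As $X$ is Cohen--Macaulay, $H^1(X\setminus Z,\OO_X)=0$. We construct $1$-forms $\omega^{(k)}$, starting from $\omega^{(0)}=\omega$, such that $\Omega(t)=\sum t^k\omega^{(k)}$ satisfies
\[
d\Omega=\Omega\wedge\partial_t\Omega.
\]
At each stage one must solve $\omega\wedge\omega^{(k+1)}=\beta$ for a $2$-form $\beta$ with $\omega\wedge\beta=0$; see \cite[Lemma 2.1.1]{CLN08}. Solutions exist on charts, and descend after averaging. They form a torsor under $\OO_X\cdot\omega$ on $X\setminus Z$, so a global solution exists.

We next solve $dT+\Omega(T)=0$ with $T\in t+\widehat{\mathfrak m}[[t]]$. Fix a Koll\'ar component $E$ over $P$. Every $1$-form on $X$ extends to a resolution \cite{GKKP} and restricts to zero on the rationally connected divisor $E$. So it has positive order along $E$.

Given $T$, the error $\theta=dT+\Omega(T)$ satisfies $d\theta=\theta\wedge(\partial_t\Omega)(T)$. If $\theta$ has order $k>0$, its initial form $\theta_0$ is therefore closed, and $\theta_0=d(\theta_0(\xi)/k)$. Subtracting a lift of $\theta_0(\xi)/k$ from $T$ raises the order of the error. Starting from $T=t$, this process converges to a solution. Let $f\in\widehat{\mathfrak m}$ solve $T(f)=0$. Then $\omega=(\partial_tT)(f)\,df$, so $f$ is a formal first integral.

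Let $Y\to X$ be a resolution, and let $Q\in Y$ be a point over $P$ on the strict transform of $\{f=0\}$. At a smooth point, a formal first integral is a formal power series in a convergent one \cite{MM80}. So a non-exceptional branch $S$ of $\{f=0\}$ at $Q$ is convergent and invariant.

The map $(S,Q)\to(X,P)$ has generic rank $n-1$. Its image lies in the formal hypersurface $\{f=0\}$. Gabrielov's theorem \cite{Gab73} says that if the generic rank equals the dimension of the formal Zariski closure of the image, then it also equals the dimension of the analytic Zariski closure. That closure is the required separatrix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}]
Pass to index one covers for $K_X$ and $K_\FF$. They are again germs of algebraic varieties, by the comparison theorem between \'etale and analytic $\mathbb Z/m$-covers of the smooth locus. The hypotheses on the singularities are preserved, and separatrices descend. So we may choose generators $\sigma$ and $\omega$.

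If $B(w)=0$ for some exceptional divisor $w$, apply Theorem \ref{t_plt}, Proposition \ref{p_adm} and Theorem \ref{t_lift} in turn. Otherwise Lemma \ref{l_codim2} shows that $\omega$ has no zeros on the charts at general points of codimension two subvarieties, and Proposition \ref{p_malgrange} applies.
\end{proof}

\section{Some questions}

Algebraicity of the ambient germ was needed only in order to quote Xu's compactness theorem. A positive answer to the following would extend Theorem \ref{t_main} to all analytic klt germs.

\begin{q}
Does the compactness theorem for Koll\'ar components hold over every complete klt local ring of equal characteristic zero?
\end{q}

We have not settled \cite[Question 8.3]{SS22} in higher co-rank. The main missing ingredient is the analogue of Corollary \ref{c_global}.

\begin{q}
Let $\GG$ be a log canonical foliation of any rank on a variety of Fano type, with $K_\GG\equiv0$. Does $\GG$ have an algebraic leaf?
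\end{q}

\end{document}
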